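\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\makeatletter
\let\c@equation\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\ad}{ad}

\title[Periodic suspension spectra]{Periodic suspension spectra and the failure of homotopical descent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blomquist and Harper proved that a $1$-connected space can be recovered from its suspension spectrum, regarded as a coalgebra. We ask what happens when the sphere spectrum is replaced by another ring spectrum $E$, and show that at each prime $p$ with $E/p\neq 0$ the answer depends on whether $E$ has nonzero mod $p$ homology. If it does, the unstable $E$-based Adams resolution of every $1$-connected space converges mod $p$. If it does not, as for topological $K$-theory and all the Morava theories, then $S^2\vee S^2$ is $E$-bad: its $E$-completion is not its $E$-localization. There are such finite complexes of arbitrarily high connectivity. We deduce that the passage from $E$-local spaces to coalgebras is neither full nor faithful, and that inequivalent $E$-local spaces can have equivalent coalgebras and equivalent $\mathbb{E}_\infty$-cochains. The key ingredient is a family of infinite sums of Whitehead products that can be rearranged in the completion but not in the localization.
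\end{abstract}

\maketitle

\section{Introduction}

All spaces in this paper are pointed, all ring spectra are associative ($\mathbb{E}_1$), and all limits, colimits and mapping spaces are the homotopy invariant ones. We write $S$ for the sphere spectrum, $\otimes$ for the smash product of spectra, and $E\otimes X$ for $E\otimes\Sigma^\infty X$. A prime $p$ is fixed throughout.

\subsection{The spaces-level Hurewicz map}
For a ring spectrum $E$, the Hurewicz homomorphism of a space $X$ is induced by a map
\[
 X\longrightarrow T(X):=\Omega^\infty(E\otimes X).
\]
This is the unit of an adjunction between spaces and left $E$-modules. Hence $E\otimes X$ is a coalgebra over the comonad $E\otimes\Omega^\infty(-)$, and the word \emph{coalgebra} will always have this meaning.

For $E=S$, Blomquist and Harper \cite{BH} proved that $X\mapsto E\otimes X$ is an equivalence between $1$-connected spaces and $1$-connected coalgebras. For general $E$ the functor inverts $E$-equivalences, so the most it can remember is the Bousfield localization $L_EX$ \cite{B75}. The problem of homotopical descent is whether it remembers that much.

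\subsection{Iterating the Hurewicz map}
Iterating $T$ gives a cosimplicial space whose totalization
\[
 X^\wedge_E:=\Tot T^{\bullet+1}X
\]
is the \emph{$E$-completion} of Bendersky and Thompson \cite{BT}. It is $E$-local, and it computes maps of coalgebras:
\begin{equation}\label{eq:maps}
 \Map_{\mathrm{coAlg}}(E\otimes X',E\otimes X)\simeq\Map_*(X',X^\wedge_E).
\end{equation}
The space $X$ is \emph{$E$-good} if $L_EX\to X^\wedge_E$ is an equivalence, and \emph{$E$-bad} otherwise. So goodness says that descent holds for maps into $L_EX$.

For connective $E$, completion is understood through connectivity estimates; see \cite{BK,B03,BH}. No such estimates are available for periodic theories. Odd spheres are good for $K$-theory \cite{BT}, but we know of no earlier result deciding whether $1$-connected finite complexes are good in general for a periodic theory.

\subsection{The main result}
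Call $E$ \emph{periodic at $p$} if $E/p\not\simeq 0$ and $H_*(E;\FF_p)=0$. Examples are $KU$, $KO$, $TMF$ and, for $n\geq 1$, the spectra $K(n)$, $E(n)$, $E_n$, $L_nS$ and $L_n^fS$. A ring spectrum with $E/p\not\simeq0$ falls under exactly one part of the following theorem.

\begin{thm}\label{thm:main}
Let $E$ be a ring spectrum.
\begin{itemize}
\item[(a)] Suppose that $E$ is periodic at $p$. Let $X$ be $S^2\vee S^2$, or $S^k\vee S^k\vee S^k$ with $k\geq 3$ odd. There is a $2$-connected finite complex $B$, with finite $p$-primary reduced homology, such that
\[
 [B,L_EX]\longrightarrow[B,X^\wedge_E]
\]
sends at least $2^{\aleph_0}$ distinct classes to zero. In particular, $X$ is $E$-bad.
\item[(b)] Suppose that $H_*(E;\FF_p)\neq 0$. For every $1$-connected space $X$ and every $2$-connected finite complex $B$ with finite $p$-primary reduced homology, the map $\Map_*(B,X)\to\Map_*(B,X^\wedge_E)$ is an equivalence. If a power of $p$ is zero in $\pi_0E$, then $X$ is $E$-good.
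\end{itemize}
\end{thm}

The new part is (a). Part (b) is a comparison argument of Bousfield \cite[\S 9]{B03}, included to show that (a) covers exactly the right class of theories. For example, let $E$ be a nonzero ring spectrum in which a power of $p$ vanishes. Then all $1$-connected spaces are $E$-good if and only if $S^2\vee S^2$ is, and this happens if and only if $H_*(E;\FF_p)\neq0$.

\subsection{Classification theorems}
Descent along $\Sigma^\infty$ implies that coalgebras classify $1$-connected spaces and the maps between them \cite{BH}. Both conclusions fail for every periodic theory. In the next three theorems $E$ is periodic at $p$.

\begin{thm}[Classification of spaces]\label{thm:objects}
There are $E$-local spaces $X_0\not\simeq X_1$ whose coalgebras $E\otimes X_0$ and $E\otimes X_1$ are equivalent. The space $X_0$ can be taken to be the localization of a finite complex of arbitrarily high connectivity.
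\end{thm}

\begin{thm}[Classification of maps]\label{thm:maps}
The functor $X\mapsto E\otimes X$ from the homotopy category of $E$-local spaces to the homotopy category of coalgebras is neither full nor faithful.
\end{thm}

\begin{thm}[Cochains]\label{thm:cochains}
If $E$ is an $\mathbb{E}_\infty$-ring, the spaces in Theorem \ref{thm:objects} can be chosen so that $E^{X_0}\simeq E^{X_1}$ as $\mathbb{E}_\infty$-$E$-algebras. Moreover, $X\mapsto E^X$ is not faithful on the homotopy category of $E$-local spaces.
\end{thm}

This contrasts with Mandell's theorem \cite{Mandell} that integral $\mathbb{E}_\infty$-cochains determine nilpotent spaces of finite type and distinguish the maps between them. It also contrasts with the later models of Yuan \cite{Yuan} and Bachmann--Burklund \cite{BB}.

\subsection{Strategy of attack and related work}
With coefficients in a finite complex admitting a $v_n$ self-map, Whitehead products of unbounded length can be placed in a single degree. Infinite sums of them make sense in every $E$-local space. We use such sums to write down classes $\omega_q$, one for each sequence $q$ of integers. In the completion, a double sum can be rearranged, and $\omega_q$ then vanishes by the Jacobi identity. In the localization, the vanishing of $\omega_q$ forces an identity of the form $1\otimes q=q'\otimes1$ in a tensor product over a countable ring. That can happen for only countably many $q$ mod $p$.

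The model for this argument is the badness of a wedge of circles in ordinary homology, due to Bousfield \cite{B77,B92} and Ivanov--Mikhailov \cite{IM1,IM2}. From this work and its Lie algebra version \cite{IMZ} we take the idea of summing commutator identities and detecting the result in a tensor product of power series modules. Infinite systems of equations in homological localizations go back to Farjoun--Orr--Shelah \cite{FOS}. Langsetmo and Stanley \cite{LS} perturbed periodic self-maps by Whitehead products. Our counting lemma is a homotopical form of Isbell's bound on dominions \cite{Isbell}.

In chromatic homotopy theory, the closest result is that of Brantner and Heuts \cite{BrH}: the $v_n$-periodic Goodwillie tower fails to converge on wedges of spheres. See also \cite{BR,Heuts}. That failure says that a completion is larger than the original space. It is compatible with goodness, since the homological localization is larger too. What we prove is that the localization contains classes which the completion loses. We do not decide whether a single sphere is good at heights $n\geq2$.

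\subsection{Organization of the paper}
Section \ref{sec:outline} constructs the classes $\omega_q$, states their properties, and deduces the theorems above. Section \ref{sec:analysis} proves those properties, together with Theorem \ref{thm:main}(b). Sections \ref{sec:periodicity} and \ref{sec:coalgebras} collect background on periodicity, Samelson products and coalgebras.

\section{Outline of the argument}\label{sec:outline}

Until Section \ref{sec:nonperiodic}, $E$ is periodic at $p$. Propositions \ref{prop:height} and \ref{prop:V} provide a height $n\geq1$ such that every $E$-equivalence is an equivalence in $K:=K(n)$. They also provide a finite complex $V$ and maps
\[
 v\colon\Sigma^dV\to V,\qquad \rho\colon V\to S^e,
\]
where $d,e>0$ are even and $v$ is an $E$-equivalence. Put
\[
 B_0=\bigvee_{0\leq j<d,\ j\text{ even}}\Sigma^jV,\qquad B=\Sigma B_0,\qquad \Pi(Y)=[B,Y]=[B_0,\Omega Y].
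\]
The group $\Pi(Y)$ is abelian. If $Y$ is $E$-local, then $v$ induces isomorphisms $[\Sigma^jV,\Omega Y]\cong[\Sigma^{j+d}V,\Omega Y]$. Through them we regard every map $\Sigma^jV\to\Omega Y$ with $j\geq0$ even as an element of $\Pi(Y)$.

A class $a\in\pi_{2i}\Omega Y$ acts on $\Pi(Y)$ by the Samelson product $\ad_a=\langle a,-\rangle$. If $2i\geq e$, it also defines an element $\bar a=a\circ\Sigma^{2i-e}\rho$ of $\Pi(Y)$. The assignment $a\mapsto\bar a$ is additive and commutes with Samelson products by spherical classes of even degree.

The following proposition and the two theorems after it are proved in Section \ref{sec:analysis}. Fix an odd integer $k\geq3$.

\begin{prop}[Infinite sums]\label{prop:sums}
Let $Y$ be $E$-local and $a\in\pi_{k-1}\Omega Y$. For every sequence $(y_i)_{i\geq0}$ in $\Pi(Y)$ there is a unique sequence $(z_i)_{i\geq0}$ in $\Pi(Y)$ with
\[
 z_i=y_i+\langle a,z_{i+1}\rangle\qquad\text{for all }i\geq0.
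\]
\end{prop}

We write $\sum_i\ad_a^i y_i$ for $z_0$. By uniqueness, this sum is additive in the sequence and natural in $(Y,a)$.

\begin{defn}\label{defn:omega}
Let $W=S^k\vee S^k\vee S^k$, with fundamental classes $a,\beta,\gamma\in\pi_{k-1}\Omega W$. Put $b=\ad_a^e\beta$ and $c=\ad_a^e\gamma$; these have even degree at least $e$. Given a map from $W$ to an $E$-local space $Y$, and $q=(q_m)\in\ZZ^\NN$, define elements of $\Pi(Y)$ by
\begin{align*}
 r_q&=\sum_m\ad_a^m(q_m\bar c),\\
 \omega_q&=\langle b,r_q\rangle+\sum_j\ad_a^j\Bigl\langle c,\ \sum_i\ad_a^i\Bigl((-1)^i\tbinom{i+j}{i}q_{i+j}\,\bar b\Bigr)\Bigr\rangle .
\end{align*}
The class $\omega_q$ is additive in $q$ and natural for maps under $W$.
\end{defn}

Separating the term $j=0$ shows that
\begin{equation}\label{eq:three}
 \omega_q=\langle b,r_q\rangle+\langle c,r'\rangle+\langle a,r''\rangle\qquad\text{for some }r',r''\in\Pi(Y).
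\end{equation}

\begin{thm}\label{thm:vanishing}
In $\Pi(W^\wedge_E)$ we have $\omega_q=0$ for every $q$.
\end{thm}

\begin{thm}\label{thm:nonvanishing}
Let $W\to Y$ be a $K$-equivalence with $Y$ an $E$-local space. The subgroup $\{q\in\ZZ^\NN:\omega_q=0\text{ in }\Pi(Y)\}$ has countable image in $\FF_p^\NN$. In particular, $\omega_q$ takes $2^{\aleph_0}$ distinct values.
\end{thm}

These two theorems give a general criterion for badness.

\begin{thm}\label{thm:criterion}
Let $X$ be a connected space. Suppose that for some $t\geq0$ the fiber $F$ of a map $X\to K(\ZZ,2)^t$ has $W$ as a retract. Then the kernel of $\Pi(L_EX)\to\Pi(X^\wedge_E)$ has at least $2^{\aleph_0}$ elements, and $X\to X^\wedge_E$ is not a $K$-equivalence.
\end{thm}

\begin{proof}
The map $W\to F\to X$ defines classes $\omega_q$ in every $E$-local space under $X$. They vanish in $\Pi(X^\wedge_E)$ by Theorem \ref{thm:vanishing}. So it suffices to show that they take $2^{\aleph_0}$ values in $\Pi(Y)$ whenever $X\to Y$ is a $K$-equivalence and $Y$ is $E$-local.

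The space $K(\ZZ_p,2)$ is $K$-local by Proposition \ref{prop:local}. Hence $X\to K(\ZZ_p,2)^t$ extends over $Y$. Let $Y'$ be the fiber of the extension, which is $E$-local. The universal $p$-adic circle fibration over $K(\ZZ_p,2)$ is $K$-orientable, because $\mathbb{C}P^\infty\to K(\ZZ_p,2)$ is a mod $p$ homology equivalence. Comparing Gysin sequences $t$ times shows that $F\to Y'$ is a $K$-equivalence.

The retraction now gives a map $Y'\to L_KF\to L_KW$ under $W$, and $L_KW$ is $E$-local. By Theorem \ref{thm:nonvanishing}, the $\omega_q$ take $2^{\aleph_0}$ values in $\Pi(Y')$. Finally $\Pi(Y')\cong\Pi(Y)$, since $B$ is $2$-connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
For $X=W$, take $t=0$. The fiber of the inclusion $S^2\vee S^2\to K(\ZZ,2)^2$ is $(S^3\times S^1)\cup_{S^1\times S^1}(S^1\times S^3)$. This is obtained from the join $S^1*S^1\simeq S^3$ by attaching two copies of $S^3\times S^1$ along null-homotopic circles. It is therefore equivalent to $S^3\vee(S^3\vee S^4)\vee(S^3\vee S^4)$, and Theorem \ref{thm:criterion} applies with $k=3$.
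\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:objects}, \ref{thm:maps} and \ref{thm:cochains}]
Choose $q$ such that $\omega=\omega_q\colon B\to L_EW$ is nonzero in $\Pi(L_KW)$. Put
\[
 X_0=L_E(W\vee\Sigma B),\qquad X_1=L_E\bigl(\operatorname{cofiber}(\omega)\bigr).
\]
Both $W$ and $B$ can be chosen as highly connected as we like.

By Theorem \ref{thm:vanishing} and \eqref{eq:maps}, the essential map $\omega$ induces the trivial map of coalgebras. It extends over $L_EB$, so faithfulness fails. Passage to coalgebras preserves cofibers and inverts $E$-equivalences. Hence $E\otimes X_1\simeq E\otimes X_0$ as coalgebras under $E\otimes W$. In the $\mathbb{E}_\infty$ case, Proposition \ref{prop:cochains} shows in the same way that $\omega$ induces the trivial map on cochains and that $E^{X_1}\simeq E^{X_0}$.

Next observe that there is no map $X_1\to L_KW$ whose restriction to $W$ is a $K$-equivalence. Such a restriction extends to a self-equivalence of $L_KW$. This self-equivalence would kill the image of $\omega$, which is nonzero.

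It follows that the coalgebra retraction $E\otimes X_1\simeq E\otimes X_0\to E\otimes W$ is not induced by a map $X_1\to L_EW$. So fullness fails.

Finally, suppose that $X_1\simeq X_0$, and consider the composite
\[
 W\to X_1\simeq X_0\to L_KW,
\]
whose last map collapses $\Sigma B$. Apply Morava $E$-cohomology $E_n^*$. The module $E_n^*(W)$ is free, and $\tilde E_n^*(B)$ is $p$-power torsion. By \eqref{eq:three}, $\omega$ is a sum of Whitehead products and so is stably null. Hence $W\to X_1$ induces the quotient of $E_n^*(X_1)$ by its torsion. The map $X_0\to L_KW$ induces the inclusion of a complement to the torsion. The composite is thus an $E_n^*$-isomorphism, hence a $K$-equivalence. This contradicts the observation above.
\end{proof}

\section{Homotopical analysis}\label{sec:analysis}

\subsection{Infinite sums in local spaces}
The equations in Proposition \ref{prop:sums} are encoded by an $E$-equivalence.

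\begin{proof}[Proof of Proposition \ref{prop:sums}]
Choose $t$ with $td\geq k-1$. Powers of $v$ on the wedge summands give maps
\[
 v^t\colon\Sigma^{td}B_0\to B_0,\qquad u\colon\Sigma^{td-k+1}B_0\to B_0.
\]
Under the bijection $(v^t)^*\colon\Pi(Y)\to[\Sigma^{td}B_0,\Omega Y]$, the element $\ad_ay$ corresponds to $\langle a,y\circ u\rangle$. Define
\[
 g\colon S^k\vee\bigvee_{i\geq0}\Sigma^{td}B\longrightarrow S^k\vee\bigvee_{i\geq0}B
\]
to be the identity on $S^k$, and on the $i$-th summand to be adjoint to $\iota_iv^t-\langle\iota,\iota_{i+1}u\rangle$. Here $\iota$ and $\iota_i$ are adjoint to the inclusions of the summands of the target.

Whitehead products are stably null, so $g$ is stably the wedge of the identity and copies of $v^t$. It is therefore an $E$-equivalence, and it induces a bijection on homotopy classes of maps to $Y$. On the classes that restrict to $a$ on $S^k$, this bijection is $(z_i)\mapsto(z_i-\langle a,z_{i+1}\rangle)$.
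\end{proof}

\subsection{Rearranging sums in the completion}
We prove Theorem \ref{thm:vanishing}. It is not enough to see that $\omega_q$ vanishes at each stage of the Tot tower, because of a possible $\lim^1$ term. We need canonical lifts of Samelson products to the fibers of the tower, and these come from the resolution by $Q=\Omega^\infty\Sigma^\infty$.

For a space $U$ and $s\geq 0$, let $\Gamma^Q_s(U)$ be the fiber of $U\to\Tot_sQ^{\bullet+1}U$. Put $\Gamma^Q_{-1}(U)=U$. Now let $U=S^{d_1}\vee\dots\vee S^{d_l}$, with $l\geq2$ and all $d_i\geq2$. Collapsing the $i$-th sphere is an idempotent $\epsilon_i$ of $U$, and these idempotents commute. In an abelian group depending functorially on $U$, call an element \emph{multilinear} if every $\epsilon_i$ kills it. The multilinear elements form a natural direct summand, so passage to them preserves exact sequences.

\begin{prop}\label{prop:lifts}
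Put $D=\sum d_i$. For $-1\leq s\leq l-3$, the map
\[
 \pi_{D-l+1}\Gamma_s^Q(U)\longrightarrow\pi_{D-l+1}U
\]
is a bijection on multilinear elements.
\end{prop}

\begin{proof}
We claim that for each $j\geq0$ there is a splitting
\[
 \Sigma^\infty Q^jU\simeq\bigvee_{\emptyset\neq J\subset\{1,\dots,l\}}Z_J
\]
in which $Z_J$ is $(\sum_{i\in J}d_i)$-connective and $\epsilon_i$ is the projection onto the summands with $i\notin J$. This is clear for $j=0$. For the inductive step use the natural Snaith splitting $\Sigma^\infty QY\simeq\bigvee_{r\geq1}D_r\Sigma^\infty Y$ for connected $Y$ \cite{Snaith}, where $D_r$ is the extended power. Each $D_r(\bigvee Z_J)$ is a wedge of terms $\bigotimes_JD_{r_J}Z_J$. Assign such a term to the union of the sets $J$ with $r_J>0$. This proves the claim.

It follows that $\pi_tQ^{j+1}U$ has no nonzero multilinear element for $t<D$. The group $\pi_t$ of the $j$-th fiber of the Tot tower is a subgroup of $\pi_{t+j}Q^{j+1}U$. Hence $\pi_t\Tot_sQ^{\bullet+1}U$ has no nonzero multilinear element for $2\leq t<D-s$. When $s\leq l-3$, this range includes $t=D-l+1$ and $t=D-l+2$.
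\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
For $s\geq0$ let $\Gamma_s$ be the fiber of $W^\wedge_E\to\Tot_sT^{\bullet+1}W$, and put $\Gamma_{-1}=W^\wedge_E$. These are $E$-local spaces. The unit of $E$ gives compatible maps $\Gamma^Q_s(W)\to\Gamma_s$. Relative Samelson products with $a$, $b$ and $c$ act on the tower $\Pi(\Gamma_s)$.

\emph{Step 1: summation.} The limit of the $\Gamma_s$ is contractible, so
\[
 \lim\Pi(\Gamma_s)=\lim\nolimits^1\Pi(\Gamma_s)=0.
\]
Let $y_\lambda\in\Pi(\Gamma_{s(\lambda)})$ be a family with finitely many members at each level. There is then a unique sequence $z_s\in\Pi(\Gamma_s)$ such that
\[
 z_s=z_{s+1}+\sum_{s(\lambda)=s}y_\lambda .
\]
Call $z_{-1}$ the \emph{sum} of the family. It is additive, it commutes with endomorphisms of the tower, and it is the ordinary sum for a finite family.

The sum does not change if each $y_\lambda$ is pushed down to a level $s'(\lambda)\leq s(\lambda)$, provided that each level still has finitely many members. Indeed, the new sequence is obtained by subtracting from $z_s$ the finitely many $y_\lambda$ with $s'(\lambda)<s\leq s(\lambda)$.

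\emph{Step 2: words.} Consider words $w=w_1\cdots w_l$ in the letters $a,b,c$ that end in $b$ or $c$. Such a word determines the iterated product $\langle w_1,\langle w_2,\dots,w_l\rangle\cdots\rangle$. This is the image of a universal multilinear product under a map $U_w\to W$, where $U_w$ is a wedge of $l$ spheres, one for each letter.

Put $s(w)=\max(l-3,-1)$. By Proposition \ref{prop:lifts}, the universal product has a unique multilinear lift to $\Gamma^Q_{s(w)}(U_w)$. Map this lift to $\Gamma_{s(w)}$ and compose with a suspension of $\rho$. We obtain an element $[w]\in\Pi(\Gamma_{s(w)})$. Uniqueness of the multilinear lifts has two consequences.
\begin{itemize}
\item[(i)] For each letter $\xi$, the image of $[\xi w]$ in $\Pi(\Gamma_{s(w)})$ is $\langle\xi,[w]\rangle$.
\item[(ii)] For each $m\geq0$, the following holds in $\Pi(\Gamma_{m-1})$:
\[
 [ba^mc]+\sum_{i=0}^m(-1)^i\binom mi[a^{m-i}ca^ib]=0.
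\]
\end{itemize}
For (i), both sides come from multilinear lifts of the same product on $U_{\xi w}$. For (ii), work on a wedge of $m+2$ spheres with classes $a_1,\dots,a_m,b,c$, and put $y=\ad_{a_1}\cdots\ad_{a_m}c$. Then $\langle b,y\rangle+\ad_y b=0$. The Jacobi identity expands $\ad_y$ as the iterated commutator
\[
 [\ad_{a_1},[\ad_{a_2},\dots,[\ad_{a_m},\ad_c]\cdots]].
\]
This gives a relation among multilinear products, and so the same relation among their lifts. Sending every $a_j$ to $a$ gives (ii).

\emph{Step 3: series.} Let $f=\sum f_ww$ be a formal series of such words with integer coefficients. Let $\sigma(f)\in\Pi(W^\wedge_E)$ be the sum of the family $f_w[w]$. Then $\sigma$ is additive, $\sigma(b)=\bar b$, and $\sigma(c)=\bar c$. By (i) and Step 1,
\[
 \sigma(\xi f)=\langle\xi,\sigma(f)\rangle .
\]
For a sequence of series $f_i$, the elements $z_i=\sigma(\sum_{j\geq i}a^{j-i}f_j)$ therefore solve the equations of Proposition \ref{prop:sums} with $y_i=\sigma(f_i)$. Hence
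\[
 \sigma\Bigl(\sum_i a^if_i\Bigr)=\sum_i\ad_a^i\sigma(f_i).
\]
Applying this to each sum in Definition \ref{defn:omega} gives
\[
 \omega_q=\sigma\Bigl(\sum_mq_m\Bigl(ba^mc+\sum_{i=0}^m(-1)^i\binom mi a^{m-i}ca^ib\Bigr)\Bigr).
\]
By (ii), the members of this family at each level add up to zero. So all the $z_s$ of Step 1 vanish, and $\omega_q=0$.
\end{proof}

\subsection{A countable ring}
For the next two subsections let $W\to Y$ be a $K$-equivalence. Then $Y$ is connected. Put $\Lambda=\Sigma^\infty_+\Omega Y$, and let $I\simeq\Sigma^\infty\Omega Y$ be the fiber of the augmentation $\Lambda\to S$. We use the same letter for an element of $\pi_*\Omega Y$ and for its images in the homotopy and $K$-homology of $I$.

For an augmented ring spectrum $A$ with augmentation ideal $I_A$, let $A_m$ be the cofiber of the multiplication map
\[
 I_A\otimes_A\dots\otimes_AI_A\longrightarrow A\qquad(m+1\text{ factors}).
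\]
As a left $A$-module, $A_m$ is an extension of $m+1$ modules on which $A$ acts through the augmentation. We call such an action \emph{trivial}.

\begin{prop}\label{prop:countable}
There is a map of augmented ring spectra $\Lambda\to A$ such that $K_*A$ is countable and the image $x\in\pi_{k-1}A$ of $a$ satisfies $x^m\neq0$ in $K_*A_m$ for every $m\geq1$.
\end{prop}

\begin{proof}
Let $Z=(L_nS^k)^\wedge_p$, and consider $W\to S^k\to\Omega^\infty Z$, where the first map projects onto the first sphere. By Proposition \ref{prop:local}, this map extends over $Y$, and $H_1(Y;\FF_p)=0$. The $p$-divisible group $H_1(Y;\ZZ)$ has no nonzero map to the derived $p$-complete group $\pi_1Z$. So the extension lifts to $\Omega^\infty\tau_{\geq2}Z$. Looping gives a map
\[
 \Lambda\longrightarrow A:=\Sigma^\infty_+\Omega^\infty Z',\qquad Z'=\tau_{\geq1}\Sigma^{-1}Z.
\]

The groups $\pi_*L_nS$ are countable (Proposition \ref{prop:local}). Hence multiplication by $p$ has countable kernel and cokernel on each $\pi_jZ'$. The Eilenberg--Mac Lane spaces $K(\pi_jZ',j)$, $j\geq1$, therefore have countable mod $p$ homology. By the Serre spectral sequence along the Postnikov tower, so does $\Omega^\infty Z'$. Thus $K_*A$ is countable.

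For the last assertion, regard $A(C)=\Sigma^\infty_+\Omega^\infty C$ as a functor of a spectrum $C$. Let $P_mA$ be its $m$-th Goodwillie approximation. The layers of this tower are the extended powers $D_iC$ \cite{AK}.

If $C$ is $j$-connective, then the fiber of $A(C)\to A(C)_m$ is $(m+1)j$-connective. So this map of functors is a $P_m$-equivalence \cite[1.6]{Goodwillie}. It follows that $A(C)\to P_mA(C)$ factors through $A(C)_m$. It now suffices to show that $x^m\neq0$ in $K_*P_mA(Z')$.

The class $x$ is induced by a map $S^{k-1}\to Z'$. This map is a $K$-equivalence, since $K$ kills spectra that are bounded above. By induction on the layers, $P_mA(S^{k-1})\to P_mA(Z')$ is a $K$-equivalence. The Snaith splitting identifies $P_mA(S^{k-1})$ with $\bigvee_{0\leq i\leq m}D_iS^{k-1}$, and the last component of $x^m$ is the bottom cell of $D_mS^{k-1}$ \cite{Snaith,AK}. Since $k-1$ is even, $D_mS^{k-1}$ is the Thom spectrum of a complex vector bundle. Its Thom class shows that the bottom cell is nonzero in $K$-homology.
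\end{proof}

We will use countability through the following lemma.

\begin{prop}\label{prop:isbell}
Let $R$ be a ring spectrum with $\pi_*R$ countable. Let $M_1$ be a right $R$-module and $M_2$ a left $R$-module, and fix homogeneous elements $\mu_i\in\pi_*M_i$. Only countably many homogeneous elements of $\pi_*(M_1\otimes_RM_2)$ have both the form $\mu_1\otimes u_2$ and the form $u_1\otimes\mu_2$.
\end{prop}

\begin{proof}
Each $M_i$ is a filtered colimit of finite cell modules. An equation $\mu_1\otimes u_2=u_1\otimes\mu_2$ is therefore the image of an equation
\[
 \mu_1'\otimes u_2'=u_1'\otimes\mu_2'\quad\text{in }\pi_*(F_1\otimes_RF_2),
\]
under maps $f_i\colon F_i\to M_i$ from finite cell modules with $f_i(\mu_i')=\mu_i$. Up to equivalence, there are countably many such data $(F_i,\mu_i',u_i')_{i=1,2}$.

Suppose that $(f_1,f_2)$ and $(g_1,g_2)$ are two pairs of maps for the same data. Applying $f_1\otimes f_2$ and $f_1\otimes g_2$ to the equation gives
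\[
 \mu_1\otimes f_2(u_2')=f_1(u_1')\otimes\mu_2=\mu_1\otimes g_2(u_2').
\]
So the element is determined by the data.
\end{proof}

\subsection{Detecting sums in the localization}
Call a left or right $\Lambda$-module \emph{complete} if it can be built, by extensions and products, from $K$-local spectra with trivial action.

\begin{prop}\label{prop:fox}
\leavevmode
\begin{itemize}
\item[(a)] The multiplication map $K_*(I\otimes_\Lambda I)\to K_*I$ is injective.
\item[(b)] Let $M$ be a complete left or right module. Any three elements of $\pi_{k-1}M$ are the values on $a,\beta,\gamma$ of a module map $I\to M$.
\end{itemize}
\end{prop}

\begin{proof}
Since $S\otimes_\Lambda S\simeq\Sigma^\infty_+Y$, there is a cofiber sequence
\[
 I\otimes_\Lambda I\longrightarrow I\longrightarrow S\otimes_\Lambda I\simeq\Sigma^{-1}\Sigma^\infty Y .
\]
The second map is the homology suspension. It takes $a,\beta,\gamma$ to a basis of $K_*\Sigma^{-1}\Sigma^\infty Y$, so it is surjective in $K$-homology. This proves (a).

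Let $C$ be the cofiber of the left module map $\bigvee_3\Sigma^{k-1}\Lambda\to I$ given by $a,\beta,\gamma$. We have just seen that $S\otimes_\Lambda C$ is $K$-acyclic. Hence $\Hom_\Lambda(C,M)\simeq0$ when $M$ is $K$-local with trivial action, and then also when $M$ is complete. This proves (b) for left modules. The proof for right modules is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
For a spectrum $C$, write $\Kbar(C)=K_*C/(v_n-1)$. This is the direct sum of the groups $K_jC$ over one period.

Let $z\in K_eV$ be the class in Proposition \ref{prop:V}. Sending $f\colon\Sigma^jV\to\Omega Y$ to $f_*(\Sigma^jz)$ defines a homomorphism $h\colon\Pi(Y)\to\Kbar(I)$. It is well defined because $v$ induces a power of $v_n$. For spherical classes $\xi$ of even degree,
\begin{equation}\label{eq:hurewicz}
 h\langle\xi,y\rangle=\xi\,h(y)-h(y)\,\xi ,
\end{equation}
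and $h(\bar\xi)=\xi$ when $\bar\xi$ is defined. Every product below has a spherical factor, so the noncommutativity of $K$ at $p=2$ plays no role.

\emph{Step 1: two module maps.} Take $A$ and $x$ from Proposition \ref{prop:countable}. Put
\[
 N_m=A_m\otimes K,\qquad M_2=\prod_{m\geq1}N_m,\qquad M_1=\prod_{m\geq1}\Hom(N_m,N_m).
\]
Here $M_2$ is a left $A$-module, and $M_1$ is a right $A$-module through the source of $\Hom$. Both are complete over $\Lambda$. Let $\mathbf 1\in\pi_0M_2$ be the family of the units $1_m\in\pi_0N_m$, and let $\mathrm{id}\in\pi_0M_1$ be the family of identity maps.

The element $x^{m+1}$ acts as zero on $K_*N_m$, because $N_m$ has $m+1$ trivial layers. On the other hand, $x^m1_m\neq0$ in $\pi_*N_m=K_*A_m$. It remains nonzero in $K_*N_m$, since $N_m$ is a $K$-module.

Proposition \ref{prop:fox}(b) gives a right module map $\partial_1\colon I\to M_1$ and a left module map $\partial_2\colon I\to M_2$, both of degree $1-k$, with
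\[
 \partial_1(a,\beta,\gamma)=(0,\mathrm{id},0),\qquad\partial_2(a,\beta,\gamma)=(0,0,\mathbf 1).
\]
For $y$ in the homotopy or the $K$-homology of $I$, we then have
\[
 \partial_1(ay-ya)=-\partial_1(y)\,x,\qquad\partial_2(ay-ya)=x\,\partial_2(y).
\]
Since $e$ is even, it follows that
\[
 \partial_1(a,b,c)=(0,\mu_1,0),\qquad\partial_2(a,b,c)=(0,0,\mu_2),
\]
where $\mu_1=\mathrm{id}\cdot x^e$ and $\mu_2=x^e\mathbf 1$.

Define a homomorphism
\[
 \varphi\colon\ZZ^\NN\to\Kbar(M_1\otimes_AM_2),\qquad\varphi(q)=\mu_1\otimes\partial_2h(r_q).
\]

\emph{Step 2: the kernel of $\varphi$ lies in $p\ZZ^\NN$.} For each $m$, the defining equations of $r_q$ give
\[
 r_q=\sum_{i\leq m}q_i\ad_a^i\bar c+\ad_a^{m+1}z_{m+1}.
\]
Hence the evaluation map $M_1\otimes_AM_2\to N_m$ takes $\varphi(q)$ to
\[
 \sum_{i\leq m}q_i\,x^{i+2e}1_m\in\Kbar(N_m).
\]
Suppose that $i$ is the least index with $p\nmid q_i$, and take $m=i+2e$. Then this element equals $q_ix^m1_m$, which is nonzero.

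\emph{Step 3: $\varphi$ takes countably many values on $\{q:\omega_q=0\}$.} Suppose that $\omega_q=0$. In the notation of \eqref{eq:three}, put $y=h(r_q)$, $y'=h(r')$ and $y''=h(r'')$. By \eqref{eq:hurewicz}, the element
\[
 b\otimes y-y\otimes b+c\otimes y'-y'\otimes c+a\otimes y''-y''\otimes a
\]
of $\Kbar(I\otimes_\Lambda I)$ maps to $h(\omega_q)=0$ in $\Kbar(I)$. It is therefore zero, by Proposition \ref{prop:fox}(a). Apply $\partial_1\otimes\partial_2$ and pass to the tensor product over $A$. Four of the six terms vanish, and the other two give
\[
 \varphi(q)=\mu_1\otimes\partial_2y=\partial_1y'\otimes\mu_2 .
\]
Now apply Proposition \ref{prop:isbell} to the ring $K\otimes A$ and the modules $K\otimes M_1$ and $K\otimes M_2$, one homogeneous component at a time. It shows that $\varphi(q)$ lies in a fixed countable set.

Steps 2 and 3 together prove the theorem.
\end{proof}

\subsection{Rings with nonzero mod $p$ homology}\label{sec:nonperiodic}
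The remaining case reduces to Bousfield--Kan completion.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Let $R(Y)=\Omega^\infty(H\FF_p\otimes Y)$, so that $Y^\wedge_p=\Tot R^{\bullet+1}Y$. The augmented cosimplicial spectrum $E\otimes X\to E\otimes T^{\bullet+1}X$ is split. Since $H_*(E;\FF_p)\neq0$, the K\"unneth theorem shows that
\[
 \tilde H_*(X;\FF_p)\longrightarrow\tilde H_*(T^{\bullet+1}X;\FF_p)
\]
is a quasi-isomorphism. As we are over a field, it is a cosimplicial homotopy equivalence, and any functor preserves this property.

The groups $\pi_*R^{j+1}Y$ are a functor of $\tilde H_*(Y;\FF_p)$. So the spectral sequence of $R^{j+1}T^{\bullet+1}X$ collapses, and $R^{j+1}X\simeq\Tot R^{j+1}T^{\bullet+1}X$. Totalizing in $j$ gives
\[
 X^\wedge_p\simeq\Tot\,(T^{\bullet+1}X)^\wedge_p .
\]
The space $X$ and every component of each $T^{s+1}X$ are nilpotent. Hence $\Map_*(B,-)$ takes their $p$-completion maps to equivalences \cite[Ch.~VI]{BK}. This proves the first assertion.

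If a power of $p$ vanishes in $\pi_0E$, each $T^{s+1}X$ is already $p$-complete. Then $X^\wedge_E\simeq X^\wedge_p$. The map $X\to X^\wedge_p$ is a mod $p$ homology equivalence, and hence an $E$-equivalence.
\end{proof}

\section{Background on periodicity and Samelson products}\label{sec:periodicity}

We use two theorems of Hopkins and Smith \cite{HS}. First, a $p$-local ring spectrum is zero if its $K(m)$-homology vanishes for all $0\leq m\leq\infty$, where $K(\infty)=H\FF_p$. Second, a finite $p$-local spectrum of type $n\geq1$ has a self-map that induces a positive power of $v_n$ in $K(n)$-homology and has cofiber of type $n+1$.

\begin{prop}\label{prop:height}
If $E$ is periodic at $p$, there is an $n\geq1$ such that every $E$-equivalence is a $K(n)$-equivalence and every finite $p$-local spectrum of type $>n$ is $E$-acyclic.
\end{prop}

\begin{proof}
Since $H_*(E;\FF_p)=0$, the unit of $E$ factors through a map $S\to C$ that is zero in mod $p$ homology, with $C$ finite. For large $m$, the Atiyah--Hirzebruch spectral sequence shows that this map is also zero in $K(m)$-homology. Hence $K(m)\otimes E\simeq0$ for large $m$.

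Apply the nilpotence theorem to the ring $E\otimes C'\otimes DC'$, where $C'$ is finite of positive type and $DC'$ is its dual. Taking $C'=S/p$ shows that $K(m)\otimes E\not\simeq0$ for some $m\geq1$. Let $n$ be the largest such $m$. Taking $C'$ of type $>n$ shows that $E\otimes C'\simeq0$. Finally, $K(n)\otimes E$ is a nonzero wedge of suspensions of $K(n)$, so $E$-acyclic spectra are $K(n)$-acyclic.
\end{proof}

\begin{prop}\label{prop:V}
With $n$ as above, there are a finite complex $V$ with finite $p$-primary reduced homology, even integers $d,e>0$, maps $v\colon\Sigma^dV\to V$ and $\rho\colon V\to S^e$, and a class $z\in\tilde K(n)_eV$, such that:
\begin{itemize}
\item[(a)] $v$ is an $E$-equivalence and induces a power of $v_n$ in $K(n)$-homology;
\item[(b)] $\rho_*z$ is the fundamental class;
\item[(c)] $V$, $v$ and $\rho$ are double suspensions.
\end{itemize}
The complex $V$ can be chosen arbitrarily highly connected, and we take it to be at least $2$-connected.
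\end{prop}

\begin{proof}
Let $C$ be a finite spectrum of type $n$. Then $DC\otimes C$ has type $n$, and the evaluation map $DC\otimes C\to S$ is surjective in $K(n)$-homology. Choose a $v_n$ self-map of $DC\otimes C$. Its cofiber is $E$-acyclic by Proposition \ref{prop:height}. For $e$ large and even, the $e$-fold suspensions of these data are realized by double suspensions of spaces and maps.
\end{proof}

\begin{prop}\label{prop:local}
Let $n\geq1$. The spaces $\Omega^\infty(L_nS^k)^\wedge_p$, $K(\ZZ_p,2)$ and $K(\ZZ/p,1)$ are $K(n)$-local. The groups $\pi_*L_nS$ are countable.
\end{prop}

\begin{proof}
Bousfield \cite{B99} proved that a $K(n)$-equivalence of spaces is a $K(i)$-equivalence for all $1\leq i\leq n$. The spectra $(L_nS^k)^\wedge_p$ and $KU^\wedge_p$ are local for $K(1)\vee\dots\vee K(n)$, so their infinite loop spaces are $K(n)$-local. The space $K(\ZZ_p,2)$ is a retract of $\Omega^\infty KU^\wedge_p$, and $K(\ZZ/p,1)$ is the fiber of its degree $p$ map.

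The spectrum $L_nS$ is $E(n)$-nilpotent \cite[5.3]{HoS}. It is therefore a retract of a finite stage of its $E(n)$-based Adams tower, and that stage has countable homotopy groups.
\end{proof}

We use the following standard facts about Samelson products; see \cite[Ch.~6]{Neis}. For maps from suspensions into $\Omega Y$, the product is bilinear and natural. It is adjoint, up to sign, to the Whitehead product. On spherical classes of even degree it is antisymmetric and satisfies the Jacobi identity. Its image in $\Sigma^\infty\Omega Y$ is the commutator for the Pontryagin product.

If $\Gamma$ is the fiber of a map $Y\to Y'$, there is also a relative product. It takes a class in $\pi_i\Omega Y$ and a map $C\to\Omega\Gamma$, with $C$ a suspension, to a map $\Sigma^iC\to\Omega\Gamma$. It is bilinear, natural in $Y\to Y'$ and in $C$, and equal to the ordinary product when $Y'$ is a point.

\section{Background on coalgebras and cochains}\label{sec:coalgebras}

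Colimits of coalgebras are computed on the underlying modules. So $X\mapsto E\otimes X$ preserves colimits and inverts $E$-equivalences. Every coalgebra is the totalization of its cofree resolution. Mapping $E\otimes X'$ into the cofree resolution of $E\otimes X$ gives the cosimplicial space $\Map_*(X',T^{\bullet+1}X)$, which proves \eqref{eq:maps}. In particular, $X\to L_EX$ induces an equivalence on $E$-completions.

\begin{prop}\label{prop:cochains}
Let $E$ be an $\mathbb{E}_\infty$-ring. If the composite $B\xrightarrow{f}X\to X^\wedge_E$ is null, then $f^*\colon E^X\to E^B$ is homotopic to the trivial map of augmented $\mathbb{E}_\infty$-$E$-algebras.
\end{prop}

\begin{proof}
Let $\mathcal M(X)$ be the space of $\mathbb{E}_\infty$-$E$-algebra maps $E^X\to E$, pointed by the augmentation. Augmented algebra maps $E^X\to E^B$ are the same as pointed maps $B\to\mathcal M(X)$. Under this correspondence, $f^*$ is the composite $B\to X\to\mathcal M(X)$.

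The augmented simplicial algebra $E^{T^{\bullet+1}X}\to E^X$ is split on underlying modules, so it is a colimit diagram. Hence $\mathcal M(X)\simeq\Tot\mathcal M(T^{\bullet+1}X)$. By naturality, $X\to\mathcal M(X)$ factors through $\Tot T^{\bullet+1}X=X^\wedge_E$.
\end{proof}

\end{document}
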